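# Scaling limits for random walks on critical long range percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study long range percolation on $\mathbb Z^d$, with connection probabilities of order $|x-y|^{-d-\alpha}$, at its critical point. Let $d\ge1$ and $\alpha<d/3$, and condition the cluster of the origin to have at least $n$ vertices. We prove that the cluster converges to the Brownian continuum random tree, both in the graph distance and in the resistance metric, and that simple random walk converges to Brownian motion on this tree. For $\alpha<2$ we also find the limit of the position of the walk, on the time scale $n^{3/2}$ and the space scale $n^{1/(2\alpha)}$. It is an $\alpha$-stable process indexed by the tree, read along the Brownian motion. This is the critical counterpart of the theorems of Crawford and Sly and of Berger and Tokushige. No spread-out assumption is made, and dimensions one, two and three are included.

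## 1. Introduction

### 1.1 Background

In long range percolation, each pair of points of $\mathbb Z^d$ is joined by an edge, independently, with a probability decaying like $|x-y|^{-s}$. Write $\alpha=s-d$. In the supercritical phase the walk on the infinite cluster scales to an $\alpha$-stable process. This was proved by Crawford and Sly [9] for $\alpha<1$, and by Berger and Tokushige [6] for $1\le\alpha<2$ and $d\ge2$. In that phase the disorder affects the limit only through a constant.

At the critical point the disorder survives in the limit. Describing the walk there is de Gennes' problem of the "ant in the labyrinth". Kesten [14] proved subdiffusivity in the plane. Kozma and Nachmias [15] computed the exponents in high dimensions, and Heydenreich, van der Hofstad and Hulshof [12] treated spread-out long range models. Scaling limits are more recent. They are known for critical branching random walks in high dimensions [5], for the triangular lattice [11], and for finite range percolation in high dimensions [19].

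For critical long range percolation with $d>3\alpha$, Hutchcroft [13] found the tail of the cluster volume and the scaling limit of the cluster as a measure on $\mathbb R^d$. That limit forgets the graph structure, so it does not determine the walk. Here we find the limits of the graph and of the walk.

### 1.2 Notation and definitions

Fix $d\ge1$ and $0<\alpha<d/3$, and put
$$s=d+\alpha,\qquad \kappa=d/\alpha-3>0 .$$
Let $J:\mathbb Z^d\setminus\{0\}\to(0,\infty)$ satisfy $J(x)=J(-x)$ and $|x|^sJ(x)\to1$ as $|x|\to\infty$. The pair $\{x,y\}$ is open with probability $1-e^{-\beta J(x-y)}$. Let $K$ be the cluster of the origin.

The critical value $\beta_c$ lies in $(0,\infty)$, see [18] for $d=1$. We use two classical facts [1, 2]: $\mathbb E|K|<\infty$ for $\beta<\beta_c$, and $\mathbb E|K|=\infty$ for $\beta=\beta_c$. From now on $\beta=\beta_c$, and $\mathbb P_n=\mathbb P(\,\cdot\mid |K|\ge n)$.

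For a graph $G$, we write $D_G$ for the graph distance and $R_G$ for the effective resistance with unit conductances. The letter $\rho$ stands for either of them. The constants $c,C$ depend only on $J$ and may change from line to line.

### 1.3 Quenched and annealed laws, and the limit process

Let $(X_k)$ be simple random walk on $K$ started at $0$. Its *quenched* law is its law given $K$. Its *annealed* law is the average of the quenched law under $\mathbb P_n$.

Let $\mathbf e$ be a Brownian excursion under Itô's measure, conditioned to have duration $\zeta\ge1$. The continuum random tree $(\mathcal T,d_{\mathcal T},\mu,o)$ is the quotient of $[0,\zeta]$ by the pseudometric $\mathbf e(u)+\mathbf e(v)-2\min_{[u,v]}\mathbf e$, see [3, 16]. The measure $\mu$ is the image of Lebesgue measure, and $o$ is the class of $0$.

Given the tree, we define two independent processes.

* $(Y_t)$ is Brownian motion on $\mathcal T$ started at $o$. This is the diffusion associated with the resistance metric $d_{\mathcal T}$ and the measure $\mu$.
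* For $\alpha<2$, $\phi:\mathcal T\to\mathbb R^d$ is the stable process indexed by $\mathcal T$. It vanishes at $o$, and its increments over non-overlapping arcs are independent. The increment over an arc of length $t$ has characteristic function $e^{-t|\theta|^\alpha}$.

The process $\phi$ is continuous in probability, and we take a measurable version. For $t>0$ the law of $Y_t$ is absolutely continuous with respect to $\mu$, so $\phi(Y_t)$ is well defined.

### 1.4 The topology of the convergence

Already in the supercritical case the Skorohod topology is too strong [9]. Here every ball of $\mathcal T$ has infinite length, so $\phi$ makes infinitely many large jumps in every ball. We therefore use the space $L^0[0,1]$ of measurable functions with the metric $\int_0^1 1\wedge|f-g|$, together with finite dimensional distributions. For metric measure spaces we use the pointed Gromov–Hausdorff–Prokhorov (GHP) topology.

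### 1.5 Statement of the main results

For comparison, here is the supercritical result.

**Theorem 1.1** ([9, 6]). *Let $d\ge2$ and $0<\alpha<2$, and suppose that the model percolates. For almost every environment in which $|K|=\infty$, the process $n^{-1/\alpha}X_{\lfloor nt\rfloor}$ converges in law in $L^q[0,1]$, $1\le q<\infty$, to an isotropic $\alpha$-stable process.*

Our main result is its critical counterpart.

**Theorem 1.2.** *Let $d\ge1$, $0<\alpha<\min(2,d/3)$ and $\beta=\beta_c$. There are constants $c_{\rm t},c_{\rm s}\in(0,\infty)$ with the following property. Put*
$$X^n(t)=\frac{X_{\lfloor c_{\rm t}n^{3/2}t\rfloor}}{c_{\rm s}\,n^{1/(2\alpha)}} .$$
*Under $\mathbb P_n$, the quenched law of $X^n$ converges in distribution to the conditional law of $(\phi(Y_t))$ given $(\mathcal T,\phi)$. This holds on $L^0[0,1]$, and for the finite dimensional distributions at positive times. In particular, the annealed law of $X^n$ converges to the law of $\phi(Y)$.*

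It rests on the following intrinsic statement, which does not need $\alpha<2$.

**Theorem 1.3.** *Let $d\ge1$, $0<\alpha<d/3$ and $\beta=\beta_c$. There are $\sigma,a,b,w\in(0,\infty)$ such that the following hold.*

1. $\mathbb P(|K|\ge n)\sim\sqrt{2/(\pi\sigma n)}$.
2. *Under $\mathbb P_n$, the spaces*
$$\Big(K,\ \frac{\sqrt\sigma}{2a\sqrt n}D_K,\ \frac1n\sum_{x\in K}\delta_x,\ 0\Big)\quad\text{and}\quad\Big(K,\ \frac{\sqrt\sigma}{2b\sqrt n}R_K,\ \frac1{wn}\sum_{x\in K}\deg(x)\delta_x,\ 0\Big)$$
*converge jointly in law, in the GHP topology, to the same tree $(\mathcal T,d_{\mathcal T},\mu,o)$.*
3. *Let $c_{\rm t}=2bw/\sqrt\sigma$. The rescaled resistance spaces and $\mathcal T$ can be coupled, and embedded isometrically in one compact metric space, so that the quenched law of $(X_{\lfloor c_{\rm t}n^{3/2}t\rfloor})_{t\ge0}$ converges almost surely to the law of $Y$ on Skorohod space.*

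Thus in time $t$ the walk moves a distance $t^{1/(3\alpha)}$, against $t^{1/\alpha}$ in Theorem 1.1. It does so inside a volume $t^{2/3}$, as the Alexander–Orbach conjecture predicts.

The threshold $d/3$ is the upper critical dimension condition. For $d\le2$ and $d/3<\alpha<1$, part 1 is known to fail [4]. We prove nothing for $\alpha\ge d/3$, and for $2\le\alpha<d/3$ we do not identify the spatial embedding.

Part 1 of Theorem 1.3 is due to Hutchcroft [13], under a regularity assumption on $J$. So are the cut-off of Section 2 and the asymptotics of the first two moments of the cut-off cluster. We rederive these because we need error bounds. To our knowledge, Theorem 1.2 and parts 2 and 3 of Theorem 1.3 are new. The bibliography of [8] lists a paper on the intrinsic geometry of critical long range clusters. We have not seen it, and it may overlap with Theorem 1.3.

### 1.6 Outline of the proof and structure of the paper

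As in [9, 6], we separate short edges from long ones. We call a cluster of short edges a *blob*. The term, and the idea of building a critical cluster out of blobs, come from [7]. We also recall related work of S. Sen on the hierarchical lattice.

When long edges have total intensity $1/L$ at each vertex, large blobs have volume $L^2$ and diameter $L$. A long edge lands on a given site with probability $O(L^{-3-\kappa})$. Hence a given path of length about $L$ is unlikely to meet any other blob, even though many blobs may overlap. This gives a comparison with a branching process, with polynomially small errors, for clusters of volume slightly larger than $L^2$.

Section 2 computes the mean size of a blob, and Section 3 gives tail bounds. Section 4 constructs the coupling with the branching process. Section 5 proves the theorems, assuming Proposition 5.1 on the convergence of four constants. Section 6 proves that proposition by applying the same coupling between consecutive scales.

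## 2. Control of the short edges

Put on each pair $\{x,y\}$ a Poisson process of rate $\beta$ on $[0,J(x-y)]$, and declare the pair open if this process is nonempty. The function $h\mapsto\beta\sum_zJ(z)\wedge h$ is continuous and strictly increasing near $0$, and is of order $h^{\alpha/s}$. For large $L$ define $h_L$ by
$$\beta\sum_zJ(z)\wedge h_L=1/L .$$
Then $h_L\asymp L^{-4-\kappa}$. Put $h_\infty=0$.

An open pair is *$L$-short* if it carries a Poisson point above $h_L$. Such an edge has length at most $CL^{1/\alpha}$. The blob $B_L$ is the cluster of $0$ formed by the $L$-short edges, viewed as a simple graph. Let $\chi_L=\mathbb E|B_L|$, and note that $B_\infty=K$.

For $L<L'\le\infty$, one passes from level $L$ to level $L'$ by adding independent Poisson edges of intensity $g_{L,L'}=\beta(J\wedge h_L-J\wedge h_{L'})$. This intensity satisfies
$$\|g_{L,L'}\|_1=\frac1L-\frac1{L'},\qquad \|g_{L,L'}\|_\infty\le CL^{-4-\kappa}.\tag{2.1}$$

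**Proposition 2.1.** *For all large $L$, we have $L\le\chi_L\le L(1+CL^{-\kappa})$.*

*Proof.* Cut an open path at its edges from the family $g_{L,\infty}$. The BK inequality gives $\mathbb E|K|\le\chi_L\sum_{j\ge0}(\chi_L/L)^j$. Since $\mathbb E|K|=\infty$, the lower bound follows.

For the upper bound we first recall an inequality of Aizenman and Newman [2]. Start from a translation invariant model and add edges of symmetric intensity $tg$. Let $\chi=\chi(t)<\infty$ be the mean cluster size, $\tau$ the two-point function, and $K(y)$ the cluster of $y$. By Russo's formula and translation invariance, the lower right derivative satisfies
$$\chi'\ge\sum_yg(y)\,\mathbb E\big[|K(0)|\,|K(y)|;\ 0\not\leftrightarrow y\big].$$
By the BK inequality, the conditional mean of $|K(y)|\mathbf 1_{0\not\leftrightarrow y}$ given $K(0)$ is at least $\chi-\chi\sum_{v\in K(0)}\tau(y-v)$. The BK inequality also gives $\mathbb E[|K(0)|;v\in K(0)]\le\chi\,\tau^{*2}(v)$. So the expectation above is at least $\chi^2(1-\tau^{*3}(y))$. Since $\sum_y\tau^{*3}(y)=\chi^3$, the function $u=1/\chi$ satisfies
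$$-u'\ge\|g\|_1-\|g\|_\infty u^{-3}.\tag{2.2}$$
As $u$ is monotone, this inequality can be integrated.

Fix $\vartheta\in[1/2,1)$ and multiply all intensities by $\vartheta$. Let $U(L)$ be the reciprocal of the mean blob size in this model. The model is subcritical, so $\inf_LU(L)>0$. We claim that
$$U(L)>1/(4L)\quad\text{for all }L\ge L_0,\tag{2.3}$$
where $L_0$ does not depend on $\vartheta$.

Suppose that $U(L)\le1/(4L)$, and put $M=1/U(L)\ge4L$. To the level $L$ model add the intensity $t\vartheta g_{M/4,M}$, for $0\le t\le1$. The resulting models are dominated by the level $M$ model. If $u>1/(4M)$ throughout, then (2.1) and (2.2) give
$$-u'\ge\vartheta\,(3/M-CM^{-1-\kappa})\ge1/M .$$
This forces $u(1)\le0$, which is impossible. Hence $U(M)\le1/(4M)$. Iterating gives $\inf U=0$, and this contradiction proves (2.3).

Now add $t\vartheta g_{L,2L}$ to the level $L$ model. By (2.3), $u>1/(8L)$ throughout, so
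$$U(L)-U(2L)\ge\vartheta\Big(\frac1{2L}-CL^{-1-\kappa}\Big).$$
Summing over $L,2L,4L,\dots$ gives $U(L)\ge\vartheta(1/L-CL^{-1-\kappa})$. Let $\vartheta\uparrow1$ and use monotone convergence. ∎

## 3. Some quantitative estimates on blobs

Call a quantity *negligible* if it is $O(L^{-A})$ for every $A$. Put $\ell=\lceil\log^2L\rceil$, and abbreviate $B=B_L$ and $\chi=\chi_L$.

The *backbone* $\mathrm{Bb}(x)$ of a vertex in a rooted graph is the set of vertices on simple paths from the root to $x$. Both the distance and the resistance from the root to $x$ depend only on the subgraph induced by $\mathrm{Bb}(x)$.

**Lemma 3.1.**

1. *We have $\mathbb E|B|^k\le C_kL^{2k-1}$, and $\mathbb Ee^{u|B|}\le\exp(u\chi+Cu^2L^3)$ for $0\le u\le cL^{-2}$.*
2. *Uniformly in $A\subset\mathbb Z^d$ and $x\notin A$, the $L$-short cluster of $x$ in $\mathbb Z^d\setminus A$ has intrinsic radius at most $L\ell$, outside an event of negligible probability.*
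3. *We have $\mathbb E\sum_{x\in B}|\mathrm{Bb}(x)|\le\chi^2$.*

*Proof.* Part 1 follows from the tree graph bound $\mathbb E|B|^k\le(2k-3)!!\,\chi^{2k-1}$ of [2]. Part 3 follows from the BK inequality, since $v\in\mathrm{Bb}(x)$ implies that $0\leftrightarrow v$ and $v\leftrightarrow x$ occur disjointly.

For part 2 we use the regeneration argument of [15]. Let $f(t)$ be the supremum, over $A$ and $x$, of the expected number of vertices of the cluster at intrinsic distance at least $t$ from $x$. Then $f(0)\le\chi$.

Given $A$ and $x$, some sphere of radius $t'\le\lceil2\chi\rceil$ has expected size at most $1/2$. Reveal all edges touching the vertices at distance less than $t'$, and delete those vertices. The remaining edges are unexplored. A vertex at distance at least $t'+t$ from $x$ is still connected to some point of the sphere, and is at distance at least $t$ from it. Hence $f(t+\lceil2\chi\rceil)\le f(t)/2$, and $f(L\ell)$ is negligible. ∎

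Call a blob *regular* if it has at most $L^2\ell$ vertices, radius at most $L\ell$, and all degrees at most $\ell$. Degrees are dominated by a Poisson variable of bounded mean, and a blob of at most $L^2\ell$ vertices lies in a box of polynomial size. So by Lemma 3.1, $B$ is irregular with negligible probability.

Let $\mathbb P^*$ be the law of the size-biased blob with a uniformly chosen vertex:
$$\mathbb E^*F(B,x)=\chi^{-1}\,\mathbb E\sum_{x\in B}F(B,x).$$
By Cauchy–Schwarz, irregularity is also negligible under $\mathbb P^*$. The two-point function is even, so $\mathbb E^*x=0$.

## 4. Coupling

Fix $L$ and $L'\in\{2L,\infty\}$, and write
$$g=g_{L,L'},\qquad\lambda=\|g\|_1,\qquad m=\lambda\chi,\qquad q=\|g\|_\infty/\lambda\le CL^{-3-\kappa}.$$

### 4.1 Independent variables

The *tree of blobs* $T$ is the following random graph. Start from a copy of $B$, with root $\varrho$. Give each vertex a Poisson($\lambda$) number of *links*. Each link is an edge to the root of a new, independent copy of $B$. Repeat this in the new copies.

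The blobs form a Galton–Watson tree with mean offspring $m$. We put the children of each blob in a uniformly random order. We regard $T$ as recording each blob as a subgraph of $\mathbb Z^d$ rooted at $0$, and $|T|$ is its number of vertices.

Independently of $T$, give the links i.i.d. displacements with law $g/\lambda$. A vertex $x$ in generation $j$ has a *lineage* $(B^i,x^i)_{0\le i\le j}$. Here $B^i$ are its ancestral blobs, $x^j=x$, and for $i<j$ the link to $B^{i+1}$ starts at $x^i\in B^i$. If $Z^i$ is the displacement of that link, we set
$$\pi(x)=\sum_{i\le j}x^i+\sum_{i<j}Z^i\in\mathbb Z^d.\tag{4.1}$$

The Mecke formula for Poisson processes gives the many-to-one identity
$$\mathbb E\sum_{x\text{ in generation }j}F(\text{lineage of }x)=\chi m^j\,\mathbb E^*F,\tag{4.2}$$
where on the right the pairs $(B^i,x^i)$ are i.i.d. with law $\mathbb P^*$. We may also include in the lineage the number $y^i$ of children of $B^i$ that come after $B^{i+1}$. The triples $(B^i,x^i,y^i)_{i<j}$ are then i.i.d. Given $(B^i,x^i)$, the variable $y^i$ is uniform on $\{0,\dots,\xi\}$, where $\xi$ is Poisson($\lambda|B^i|$).

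### 4.2 The coupling

Call $u\in T$ *doubled* if $\pi(u)=\pi(v)$ for some other $v\in T$. Call $x$ *dirty* if its backbone in $T$ contains a doubled vertex. Let $\mathcal G$ be the event that no root of a blob is doubled.

**Lemma 4.1.** *One can couple $(T,\pi)$ with $B_{L'}$, and choose a set $T'\subset T$ of kept vertices, so that the following hold.*

1. *The map $\pi$ is a bijection from $T'$ to the vertices of $B_{L'}$.*
2. *On $\mathcal G$, it is a graph isomorphism from the subgraph induced by $T'$. Moreover, $T'$ contains every path from $\varrho$ that has no doubled vertex.*
3. *Treat the blobs in breadth-first order. Conditionally on the past, the kept part of a blob is either empty or distributed as an $L$-short cluster in the complement of a given set.*

*Proof.* Go through the blobs in breadth-first order, and let $A$ be the image of the vertices kept so far. Consider a blob with root $v$. Discard it if its link starts at a vertex that was not kept, or if $\pi(v)\in A$. Otherwise, delete the vertices that $\pi$ maps into $A$, and keep the component of $v$ in what remains.

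This component is distributed as the $L$-short cluster of $\pi(v)$ in $\mathbb Z^d\setminus A$. That is the correct conditional law in the percolation model, because all $L$-short edges leaving $A$ are known to be absent.

Next reveal the links of the newly kept vertices, one vertex at a time. The links of a vertex $u$ form a Poisson process of intensity $g$. Use them as the added edges at $\pi(u)$, ignoring those that end at a site whose added edges were revealed earlier. In this way each pair is examined only once, with the correct law. So the procedure is an exploration of $B_{L'}$, which proves parts 1 and 3.

On $\mathcal G$, no link is ignored, and no link ends at a site that another blob uses. The edges found are therefore exactly the edges of $T$ between kept vertices. Finally, a neighbour of a kept vertex is kept unless it is doubled. ∎

On $\mathcal G$ the cluster $B_{L'}$ is thus a subgraph of $T$. By Rayleigh monotonicity and the remark on backbones in Section 3, for finite $T$,
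$$\begin{aligned}&\rho_{B_{L'}}(0,\pi x)\ge\rho_T(\varrho,x)\quad\text{for }x\in T',\\&x\in T'\ \text{ and equality holds, if }x\text{ is not dirty.}\end{aligned}\tag{4.3}$$

**Lemma 4.2.** *Let $k_T$ be the number of blobs of $T$.*

1. *We have $\mathbb P(\mathcal G^c\mid T)\le qk_T|T|$. Given $T$, a set $\gamma\subset T$ contains a doubled vertex with probability at most $q|\gamma||T|$.*
2. *For all $V$ and $j_0\le\infty$,*
$$\mathbb E\big[\#\{\text{dirty vertices of generation}\le j_0\};\ |T|\le V\big]\le qV\chi^2\sum_{j\le j_0}(j+1)m^j .$$

*Proof.* The map $\pi$ is injective on each blob. If $u$ and $v$ lie in different blobs, then $\pi(u)-\pi(v)$ contains a displacement that is independent of all its other terms. Hence $\mathbb P(\pi(u)=\pi(v)\mid T)\le q$ for all $u\ne v$, which gives part 1.

The backbone of $x$ in $T$ is the union of the backbones of the $x^i$ in the $B^i$. By Lemma 3.1, each of these has mean size at most $\chi$ under $\mathbb P^*$. Apply part 1 with $\gamma=\mathrm{Bb}(x)$, and then use (4.2). ∎

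## 5. Proof of Theorems 1.2 and 1.3

Define
$$\sigma_L=\frac{\mathbb E^*|B|}{\chi^2},\qquad a_L=\frac{\mathbb E^*D_B(0,x)}{\chi},\qquad b_L=\frac{\mathbb E^*R_B(0,x)}{\chi},\qquad w_L=\mathbb E^*\deg_B(x).$$
The following proposition is proved in Section 6.

**Proposition 5.1.** *As $L\to\infty$ along powers of two, $\sigma_L,a_L,b_L,w_L$ converge to limits $\sigma,a,b,w\in(0,\infty)$. If $\alpha<2$, then also $\mathbb E^*|x|^2\le CL^{2/\alpha}$.*

In this section $L'=\infty$, so that $\lambda=1/L$ and $m=1+O(L^{-\kappa})$. Given $n$, let $L$ be the largest power of two with $L^{2+\kappa/10}\le n$. Put
$$N=n/L^2\asymp L^{\kappa/10},\qquad\nu=n/L,\qquad j_0=\lfloor\ell\sqrt N\rfloor .$$
Then $m^j\le2$ for $j\le j_0$ and large $n$. A tree of volume of order $n$ will have about $\nu$ blobs and about $\sqrt N$ generations.

### 5.1 The first approximation: the tree of blobs

We compare heights with the depth-first walk, following Marckert and Mokkadem [17].

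**Lemma 5.2.** *Outside an event of negligible probability, the following holds in the generations $j\le j_0$ of $T$. All blobs are regular, and all degrees in $T$ are at most $3\ell$. For every lineage, and each of the four choices*
$$\eta^i=D_{B^i}(0,x^i)/L,\qquad R_{B^i}(0,x^i)/L,\qquad|B^i|/L^2,\qquad y^i/L,$$
*we have $\big|\sum_{i<j}(\eta^i-\mathbb E^*\eta)\big|\le N^{1/3}$. The four means $\mathbb E^*\eta$ tend to $a$, $b$, $\sigma$ and $\sigma/2$ respectively.*

*Proof.* These generations contain at most $2(j_0+1)$ blobs on average, which gives the first claim. Under $\mathbb P^*$, each $\eta$ lies in $[0,2\ell]$ outside a negligible event, and truncating it there changes its mean negligibly. By Hoeffding's inequality, a deviation of size $N^{1/3}$ has probability at most $2\exp(-cN^{1/6}/\ell^3)$ plus a negligible term. Now sum over lineages using (4.2).

The limits of the means come from Proposition 5.1 and the identity $\mathbb E^*y=\lambda\mathbb E^*|B|/2$. ∎

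List the blobs in depth-first order, and let $H_k$ be the generation of the $k$-th blob, for $k\ge0$.

**Lemma 5.3.** *We have $\mathbb P(|T|\ge n)\sim\sqrt{2/(\pi\sigma n)}$. Conditionally on $|T|\ge n$, the tree is finite with probability tending to one, and*
$$\Big(\frac{k_T}{\nu},\ \Big(\frac{H_{\lfloor uk_T\rfloor}}{\sqrt N}\Big)_{0\le u<1}\Big)\Longrightarrow\Big(\zeta,\ \Big(\frac{2\mathbf e(u\zeta)}{\sqrt\sigma}\Big)_{0\le u<1}\Big)$$
*in the uniform norm. In probability, uniformly in $k\le k_T$, the first $k$ blobs have $kL+o(n)$ vertices and total degree $wkL+o(n)$.*

*Proof.* Explore a sequence of independent copies of $T$ in depth-first order. The blobs met, together with their numbers of children $\xi_k$, are i.i.d. Put $S_k=\sum_{i<k}(\xi_i-1)$. By Lemma 3.1 and Propositions 2.1 and 5.1,
$$\mathbb E\xi-1=O(L^{-\kappa}),\qquad\operatorname{Var}\xi=m+\lambda^2\operatorname{Var}|B|\sim\sigma L,\qquad\mathbb E\xi^4\le CL^3 .$$
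We have $\nu L^{-\kappa}=o(\sqrt n)$ and $\nu L^3/n^2=1/N\to0$. Donsker's theorem for triangular arrays therefore gives $S_{\lfloor\nu t\rfloor}/\sqrt{\sigma n}\Rightarrow W_t$, where $W$ is a standard Brownian motion.

The volume of a blob has mean $(1+o(1))L$, and its total degree has mean $(w+o(1))L$. Both have second moment at most $C\ell^2L^3$. Since $\nu\ell^2L^3/n^2\to0$, Chebyshev's inequality and monotonicity give the two laws of large numbers, uniformly in $k\le M\nu$ for any fixed $M$.

The quantity $S_k-\min_{i\le k}S_i$ equals $\sum_iy^i$ along the lineage of the $k$-th blob. Apply Lemma 5.2 to the first $n$ trees. If some $k\le M\nu$ had $H_k=j_0$, then $S_k-\min_{i\le k}S_i$ would be at least $c\ell\sqrt n$. This has probability tending to zero. Lemma 5.2 then gives, in probability,
$$\max_{k\le M\nu}\Big|S_k-\min_{i\le k}S_i-\tfrac\sigma2LH_k\Big|=o(\sqrt n).$$
Thus $H_{\lfloor\nu t\rfloor}/\sqrt N$ converges, jointly with $S$, to $(2/\sqrt\sigma)(W_t-\min_{[0,t]}W)$.

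The trees are the excursions of $S$ above its running minimum. The first tree of volume at least $n$ has the law of $T$ given $|T|\ge n$. Almost surely, no excursion of $W$ has duration exactly one, the local minima of $W$ are distinct, and $W$ goes strictly lower immediately after each excursion. Hence the first tree of volume at least $n$ converges to the first excursion of duration at least one, as in [16, Section 1].

Finally, the number of earlier trees is geometric with parameter $\mathbb P(|T|\ge n)$, and it equals $-S$ at the start of this tree. After division by $\sqrt{\sigma n}$, it converges to an exponential variable of rate $\sqrt{2/\pi}$. This gives the first claim. ∎

### 5.2 The second approximation: the cluster

Let $\Delta(x,y)$ be the distance, in the genealogical tree, between the blobs containing $x$ and $y$.

**Lemma 5.4.** *Condition on $|T|\ge n$. With probability tending to one, $\mathcal G$ holds and at most $L^{2-\kappa/2}$ vertices are dirty. Moreover, in probability,*
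$$\max_{x,y\in T'}|D_K(\pi x,\pi y)-aL\Delta(x,y)|+\max_{x,y\in T'}|R_K(\pi x,\pi y)-bL\Delta(x,y)|=o(\sqrt n).$$

*Proof.* The conditioning event has probability of order $1/(L\sqrt N)$, so negligible events stay negligible. By Lemma 5.3 we may assume that $|T|\le n\ell$, that $k_T\le\nu\ell$, and that $T$ has at most $j_0$ generations. We may also assume the conclusion of Lemma 5.2. By Lemmas 3.1(2) and 4.1(3), we may assume that the kept part of every blob has radius at most $L\ell$.

By Lemma 4.2, $\mathcal G$ fails with probability at most $q\nu n\ell^2\le CL^{-\kappa}N^2\ell^2\to0$. The conditional expected number of dirty vertices is at most
$$C\,qn\ell\,L^2j_0^2\cdot L\sqrt N\le CL^{2-\kappa}N^{5/2}\ell^3=o(L^{2-\kappa/2}).$$
This proves the first assertion.

For $x\in T$, let $\hat x$ be the root of the ancestral blob $\lceil N^{2/5}\rceil$ generations before $x$. If there is no such blob, let $\hat x=\varrho$. We claim that $\hat x$ is not dirty. For $\varrho$ this holds on $\mathcal G$.

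Otherwise, suppose that $\hat x$ is dirty. Then every vertex in its blob and in all descendant blobs is dirty. By Lemma 5.2, the blobs of the lineage between $\hat x$ and $x$ contain at least $L^2(cN^{2/5}-2N^{1/3})\ge L^2$ vertices. This contradicts the first assertion.

If $x\in T'$, then
$$D_K(\pi\hat x,\pi x)\le CN^{2/5}L\ell=o(\sqrt n).$$
By (4.3), $\rho_K(0,\pi\hat x)=\rho_T(\varrho,\hat x)$. Links are bridges, so this last quantity is a sum along the lineage, with each link contributing one. Lemma 5.2 now gives the required estimate for the pair $(\varrho,x)$, uniformly in $x\in T'$.

For a general pair, let $u$ and $v$ be the last vertices of the lineages of $x$ and $y$ in their last common blob. Identify $K$ with $T'$. Since links are bridges,
$$\rho_K(x,y)=\big(\rho_K(\varrho,x)-\rho_K(\varrho,u)\big)+\rho_K(u,v)+\big(\rho_K(\varrho,y)-\rho_K(\varrho,v)\big).$$
The middle term is at most $2L\ell=o(\sqrt n)$, and the lemma follows. ∎

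**Proof of Theorem 1.3, parts 1 and 2.** We always have $|K|\le|T|$. Given $|T|\ge n$, we have $|T|-|K|=o(n)$ in probability, and $|T|/n\Rightarrow\zeta$, which has no atom at $1$. Hence $\mathbb P(|K|\ge n\mid|T|\ge n)\to1$. This proves part 1. It also shows that conditioning on $|K|\ge n$ and on $|T|\ge n$ give laws at total variation distance $o(1)$. We use the latter conditioning.

List the vertices of $T$ blob by blob in depth-first order, repeating each vertex as many times as its degree. Let $x_n(u)$ be the entry at relative position $u\in[0,1]$. Define a surjection $p_n:[0,1]\to K$ by $p_n(u)=\pi(x_n(u))$ if $x_n(u)$ is kept, and $p_n(u)=\pi(\hat x_n(u))$ otherwise. Let $p(u)\in\mathcal T$ be the class of $u\zeta$.

The genealogical distance between the $k$-th and $k'$-th blobs is $H_k+H_{k'}-2\min_{[k,k']}H+O(1)$. By Lemmas 5.3 and 5.4 and Skorohod's representation, we may therefore assume that
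$$\sup_{u,u'}\Big|\frac{\sqrt\sigma}{2b\sqrt n}R_K(p_n(u),p_n(u'))-d_{\mathcal T}(p(u),p(u'))\Big|\to0\quad\text{a.s.},\tag{5.1}$$
and likewise for $D_K$ with $a$ in place of $b$. The point $p_n(0)$ is at distance $o(\sqrt n)$ from $0$.

Only $O(\ell L^{2-\kappa/2})=o(n)$ edges of $T$ are missing from $K$. So $p_n$ maps Lebesgue measure to the normalized degree measure of $K$, up to $o(1)$ in total variation. The total degree of $K$, divided by $wn$, tends to $\zeta$. Together with (5.1), this is GHP convergence for the degree measure.

By Lemma 5.3, listing each vertex only once changes relative positions by $o(1)$, uniformly. This gives the statement for the counting measure. ∎

### 5.3 The embedding

Assume $\alpha<2$, and put
$$A_\alpha=\int_{\mathbb R^d}(1-\cos z_1)|z|^{-s}\,dz,\qquad c_{\rm s}=(2\beta A_\alpha/\sqrt\sigma)^{1/\alpha}.$$

**Lemma 5.5.** *Regard $p_n$ as a function with values in $\mathbb Z^d$. Jointly with the convergence above, $p_n/(c_{\rm s}n^{1/(2\alpha)})$ converges in law in $L^0[0,1]$ to $\phi\circ p$.*

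*Proof.* Write $\pi=\pi_{\rm short}+\pi_{\rm long}$ for the two sums in (4.1). The $x^i$ are centred under $\mathbb P^*$. So (4.2) and Proposition 5.1 give
$$\mathbb E\sum_{x\text{ of generation}\le j_0}|\pi_{\rm short}(x)|^2\le CLj_0^2L^{2/\alpha}.$$
Divide by $\mathbb P(|T|\ge n)$, and recall that degrees are at most $3\ell$. We obtain, in probability,
$$n^{-1/\alpha}\int_0^1|\pi_{\rm short}(x_n(u))|^2du=O(\ell^3N^{1/2-1/\alpha})\to0 .$$
The vertices that are not kept occupy a set of $u$ of measure $o(1)$. It thus suffices to treat
$$\Phi_n(u)=\pi_{\rm long}(x_n(u))/(c_{\rm s}n^{1/(2\alpha)}).$$

Let $Z$ be the displacement of a link, and let $k=\theta n^{-1/(2\alpha)}$ with $\theta\ne0$ fixed. Then
$$1-\mathbb Ee^{ik\cdot Z}=L\beta\sum_z(J(z)\wedge h_L)(1-\cos k\cdot z).$$
With $J$ in place of $J\wedge h_L$, the sum is asymptotic to $A_\alpha|k|^\alpha$. The two sums differ by at most
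$$C|k|^2L^{(2-\alpha)/\alpha}=C|k|^\alpha\big(|\theta|N^{-1/(2\alpha)}\big)^{2-\alpha}=o(|k|^\alpha).$$
Hence $1-\mathbb Ee^{ik\cdot Z}\sim\beta A_\alpha|\theta|^\alpha/\sqrt N$. Consequently a sum of $(2t/\sqrt\sigma+o(1))\sqrt N$ displacements, divided by $c_{\rm s}n^{1/(2\alpha)}$, converges to a variable with characteristic function $e^{-t|\theta|^\alpha}$.

Given $T$, the displacements are i.i.d. The lineages of finitely many points $x_n(u_i)$ form a finite tree. By Lemma 5.3, its segment lengths divided by $2\sqrt{N/\sigma}$ converge to those of the subtree of $\mathcal T$ spanned by $o$ and the $p(u_i)$. So the conditional finite dimensional distributions of $\Phi_n$ converge to those of $\phi\circ p$.

The same estimate and the continuity of $p$ give
$$\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{|u-u'|\le\delta}\mathbb E\big[1\wedge|\Phi_n(u)-\Phi_n(u')|\ \big|\ T\big]=0 .$$
Approximating by step functions on a fine grid yields convergence in $L^0[0,1]$. ∎

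### 5.4 The final step: the random walk

We use the following case of Croydon's theorem [10, Theorems 1.2 and 7.1].

> Let $F_n$ and $F$ be compact resistance metric spaces, isometrically embedded in one compact metric space. Suppose that they carry roots and finite measures of full support. If the sets converge in the Hausdorff distance, the measures converge weakly, and the roots converge, then the associated processes started at the roots converge in law on Skorohod space.

**Proof of Theorem 1.3, part 3.** Work on a probability space on which (5.1) holds, and fix a realization. Let $K_n$ be the $n$-th cluster with its rescaled resistance metric. Glue each $K_n$ to $\mathcal T$ along the pairs $(p_n(u),p(u))$, at a distance that tends to zero and exceeds the left side of (5.1). This gives a compact metric space $\mathbb M$ in which the hypotheses of Croydon's theorem hold.

The process associated with $K_n$ is simple random walk jumping at rate $c_{\rm t}n^{3/2}$. The limit $Y$ is continuous. The law of large numbers for the Poisson clock therefore transfers the convergence to discrete time. ∎

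The map $\phi$ is not continuous, so Theorem 1.2 needs one more ingredient, a standard heat kernel bound.

**Lemma 5.6.** *Let $G$ be a finite connected graph with total degree $V>0$ and resistance diameter $R_*$. For $k\ge2$,*
$$p_k(x,y):=\frac{P_x(X_k=y)}{\deg y}\le\frac2V+\frac{R_*}{\lfloor k/2\rfloor}.$$

*Proof.* Let $(\lambda_i,f_i)$ be the nonconstant eigenpairs of the walk, orthonormal in $\ell^2(\deg)$, and let $\mathcal E$ be the Dirichlet form. Every $f$ of mean zero satisfies $f(x)^2\le R_*\mathcal E(f)$. Taking $f=\sum_if_i(x)f_i/(1-\lambda_i)$ gives $\sum_if_i(x)^2/(1-\lambda_i)\le R_*$. Hence
$$p_{2j}(x,x)+p_{2j+1}(x,x)\le\frac2V+R_*\max_{|\lambda|\le1}\lambda^{2j}(1-\lambda^2)\le\frac2V+\frac{R_*}j .$$
Finally, $p_k(x,y)\le\max_zp_{2\lfloor k/2\rfloor}(z,z)$ by Cauchy–Schwarz and the Markov property. ∎

**Proof of Theorem 1.2.** Choose the representation so that the convergence in Lemma 5.5 also holds almost surely, and fix a realization. Let $\bar\mu_n$ be the normalized degree measure on $K_n$, and let $\bar\mu=\mu/\zeta$. Write $Y^n_t$ for the point $X_{\lfloor c_{\rm t}n^{3/2}t\rfloor}$ viewed in $\mathbb M$. Write $\phi_n(x)=x/(c_{\rm s}n^{1/(2\alpha)})$, so that $X^n=\phi_n(Y^n)$.

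Fix $t>0$. By Lemma 5.6, for large $n$ the law of $Y^n_t$ is at most $C'(1+1/t)\bar\mu_n$. Here $C'$ depends only on $\mathcal T$ and $J$. Passing to the limit, the law of $Y_t$ is at most $C'(1+1/t)\bar\mu$.

Given $\delta>0$, Lusin's theorem provides a continuous $\psi:\mathbb M\to\mathbb R^d$ with $\int1\wedge|\psi-\phi|\,d\bar\mu\le\delta$. We have $p_n\to p$ uniformly in $\mathbb M$, and $\phi_n\circ p_n\to\phi\circ p$ in $L^0[0,1]$. Therefore
$$\limsup_n\int1\wedge|\psi-\phi_n|\,d\bar\mu_n\le\delta .$$
It follows that the quenched expectations satisfy
$$\limsup_nE\big[1\wedge|X^n(t)-\psi(Y^n_t)|\big]\le C'(1+1/t)\delta,\qquad E\big[1\wedge|\phi(Y_t)-\psi(Y_t)|\big]\le C'(1+1/t)\delta .$$

By Theorem 1.3(3), $\psi(Y^n)$ converges in law to $\psi(Y)$, locally uniformly. Letting $\delta\to0$ gives convergence of the finite dimensional distributions. Since $\int_0^11\wedge C'(1+1/t)\delta\,dt\to0$, it also gives convergence in $L^0[0,1]$.

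Thus the quenched laws converge almost surely in this representation, and hence in distribution under $\mathbb P_n$. ∎

## 6. Proof of Proposition 5.1

We apply the coupling with $L'=2L$. Now $\lambda=1/(2L)$ and $m=\frac12+O(L^{-\kappa})$, so $T$ is subcritical. Put $\varepsilon=L^{-\kappa/2}$ and $\bar\chi=\chi/(1-m)$. By Proposition 2.1, $\chi_{2L}=(1+O(\varepsilon))\bar\chi$.

**Step 1: the branching process preserves the constants.** We have $\mathbb E|T|=\bar\chi$. Conditioning on the first blob gives
$$\mathbb E|T|^2=(1+\lambda\bar\chi)^2\,\mathbb E|B|^2+m\,\mathbb E|T|^2,\qquad\text{where }1+\lambda\bar\chi=\frac1{1-m}.$$
Let $r_L$ denote $a_L$ if $\rho=D$, and $b_L$ if $\rho=R$. The identity above and (4.2) yield
$$\mathbb E|T|^2=\sigma_L\bar\chi^3,\qquad\mathbb E\sum_{x\in T}\rho_T(\varrho,x)=(r_L+\lambda)\bar\chi^2,\qquad\mathbb E\sum_{x\in T}\deg_T(x)=(w_L+2\lambda)\bar\chi .\tag{6.1}$$
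For the middle identity, note that a vertex of generation $j$ contributes $(j+1)r_L\chi+j$ on average.

**Step 2: few vertices are lost.** By Lemma 3.1, the number $\xi$ of children of a blob satisfies $\mathbb Ee^{t\xi}\le\exp(tm+CLt^2)$ for $0\le t\le c/L$. Applying Chernoff's bound to the depth-first walk gives $\mathbb P(k_T>k)\le e^{-ck/L}$. Similarly, the first $k$ blobs have more than $CkL$ vertices with probability at most $e^{-k/L}$. In particular, all moments of $|T|$ are polynomially bounded in $L$.

Let $\mathcal R$ be the event that:

* $T$ has at most $\ell$ generations, $L\ell$ blobs and $CL^2\ell$ vertices;
* all its blobs are regular, and all its degrees are at most $3\ell$.

The complement of $\mathcal R$ is negligible, and so is its contribution to each expectation below. The same is true of the event that $B_{2L}$ is irregular.

On $\mathcal R$, a geodesic from $\varrho$ to a given $x\in T$ has at most $CL\ell^2$ vertices. Lemmas 4.1 and 4.2 therefore give, for large $L$,
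$$\mathbb P(\mathcal G\text{ holds and }x\in T'\mid T)\ge1-CL^{-\kappa}\ell^3\ge1-\varepsilon\qquad\text{on }\mathcal R.\tag{6.2}$$
Lemma 4.2 also gives
$$\mathbb E\big[\#\{\text{dirty vertices}\}+|T|\mathbf 1_{\mathcal G^c};\ \mathcal R\big]\le C\varepsilon L .\tag{6.3}$$
Estimate (6.2) holds conditionally on $T$, so it produces relative errors. This is what makes the limits positive.

**Step 3: convergence.** By (6.2) and the bound $|B_{2L}|\le|T|$,
$$(1-2\varepsilon)\,\mathbb E[|T|^2;\mathcal R]\le\mathbb E|B_{2L}|^2\le\mathbb E|T|^2 .$$
Since $\mathbb E|T|^2\ge1$, the negligible term can be absorbed, and (6.1) gives $\sigma_{2L}=(1+O(\varepsilon))\sigma_L$. The errors are summable along powers of two. So $\sigma_L$ converges to a limit in $(0,\infty)$.

Next, (4.3) and (6.2) give
$$r_{2L}\chi_{2L}^2\ge(1-\varepsilon)\,\mathbb E\Big[\sum_{x\in T}\rho_T(\varrho,x);\ \mathcal R\Big].$$
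The term $\lambda$ in (6.1) absorbs the negligible error, so $r_{2L}\ge(1-C\varepsilon)r_L$.

For the upper bound, on $\mathcal G$ a vertex that is not dirty contributes the same amount in $B_{2L}$ as in $T$. Any other vertex of a regular $B_{2L}$ contributes at most $CL\ell$. By (6.1) and (6.3),
$$r_{2L}\le(1+C\varepsilon)(r_L+\lambda)+C\varepsilon\ell .$$
These two inequalities show that $r_L$ is bounded and has summable increments. As $r_L>0$, the first one shows that the limit is positive.

On $\mathcal G$, every edge of $T$ that is missing from $B_{2L}$ touches a dirty vertex. The degree bounds and (6.3) therefore give
$$|w_{2L}\chi_{2L}-(w_L+2\lambda)\bar\chi|\le C\ell\varepsilon L .$$
So $w_L$ converges. A blob is connected, so its total degree is at least $2(|B|-1)$, and hence $w\ge2$.

Finally, let $v_L=\mathbb E^*|x|^2$, which is finite. The displacements are centred and now have length at most $CL^{1/\alpha}$. Since $B_{2L}\subset\pi(T)$, (4.1) and (4.2) give
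$$v_{2L}\chi_{2L}\le\sum_{j\ge0}\chi m^j\big((j+1)v_L+CjL^{2/\alpha}\big).$$
That is, $v_{2L}\le(2+C\varepsilon)v_L+CL^{2/\alpha}$. If $\alpha<2$, then $2^{2/\alpha}>2$, and induction gives $v_L\le CL^{2/\alpha}$. ∎

## References

[1] M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987).

[2] M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[3] D. Aldous. The continuum random tree III. *Ann. Probab.* 21 (1993).

[4] J. Bäumler and N. Berger. Isoperimetric lower bounds for critical exponents for long-range percolation. arXiv:2204.12410.

[5] G. Ben Arous, M. Cabezas and A. Fribergh. Scaling limit for the ant in high-dimensional labyrinths. *Comm. Pure Appl. Math.* 72 (2019).

[6] N. Berger and Y. Tokushige. Scaling limits for random walks on long range percolation clusters. arXiv:2403.18532.

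[7] S. Bhamidi, N. Broutin, S. Sen and X. Wang. Scaling limits of random graph models at criticality: universality and the basin of attraction of the Erdős–Rényi random graph. arXiv:1411.3417.

[8] A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[9] N. Crawford and A. Sly. Simple random walk on long-range percolation clusters II: scaling limits. *Ann. Probab.* 41 (2013).

[10] D. A. Croydon. Scaling limits of stochastic processes associated with resistance forms. *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018).

[11] I. Đanković, M. Markering, J. Miller and Y. Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.

[12] M. Heydenreich, R. van der Hofstad and T. Hulshof. Random walk on the high-dimensional IIC. *Comm. Math. Phys.* 329 (2014).

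[13] T. Hutchcroft. Critical long-range percolation I: High effective dimension. Preprint (2025).

[14] H. Kesten. Subdiffusive behavior of random walk on a random cluster. *Ann. Inst. H. Poincaré Probab. Statist.* 22 (1986).

[15] G. Kozma and A. Nachmias. The Alexander–Orbach conjecture holds in high dimensions. *Invent. Math.* 178 (2009).

[16] J.-F. Le Gall. Random trees and applications. *Probab. Surveys* 2 (2005).

[17] J.-F. Marckert and A. Mokkadem. The depth first processes of Galton–Watson trees converge to the same Brownian excursion. *Ann. Probab.* 31 (2003).

[18] C. M. Newman and L. S. Schulman. One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$. *Comm. Math. Phys.* 104 (1986).

[19] Scaling limits of random walks on critical percolation clusters. arXiv:2612.14042.
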